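\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\wQ}{\widehat Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Generic pairs of diffeomorphisms]{Generic pairs of diffeomorphisms have no common invariant measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study invariant measures of groups generated by two diffeomorphisms of a closed manifold. We prove that in every positive dimension and for every $1\le r\le\infty$, the pairs of $C^r$ diffeomorphisms with no common invariant probability measure form an open dense set. The main step is an essential spectral gap for the action of a randomly perturbed pair on half-densities.
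\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A diffeomorphism of a closed manifold $M$ always preserves a probability measure, but two diffeomorphisms need not preserve the same one. Since the work of Furstenberg on random matrices (\cite{Fu}), the absence of a common invariant measure has been the basic nondegeneracy hypothesis of random dynamics. Under it, Baxendale found stationary measures along which volume is contracted (\cite{Ba}), Malicet proved local contraction on the circle (\cite{Ma}), and Gorodetski, Kleptsyn and Monakov showed that all stationary measures are H\"older (\cite{GKM}). This raises the question whether the hypothesis is generic. On the circle it is, since one can take two Morse--Smale maps with disjoint sets of periodic points. In higher dimensions Morse--Smale maps are not dense, and to our knowledge the question has been open.

In this paper we answer it. We prove that \emph{for every closed connected manifold $M$ of positive dimension and every $1\le r\le\infty$, the pairs $(f,g)\in\Diff^r(M)^2$ with no common invariant probability measure form an open dense set} (Theorem \ref{main}). In particular, for such a generic pair all stationary measures are H\"older (Corollary \ref{cor}).

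The closest earlier results are of two kinds. Avila and Bochi proved that a $C^1$-generic map has no \emph{absolutely continuous} invariant probability measure (\cite{AB}). Singular invariant measures of random systems are constrained by the rigidity theorems of \cite{BR,BEFR1,BEFR2,BZ}, which require hypotheses on the derivatives, such as expansion on average. The genericity of expansion on average for volume preserving pairs is the subject of a conjecture going back to Dolgopyat and Krikorian (\cite{DK}, see \cite{DD}), and our question is a dissipative counterpart of it. We need no expansion hypothesis, and use neither Pesin theory nor measure rigidity.

Let us describe the argument.

In Section \ref{prel} we construct a random $C^\infty$-small perturbation of a given pair, made of independent translations of small cubes of all sizes (Subsection \ref{model}). We then show that the perturbed pair almost surely has few near-returns (Section \ref{rec}). Here we use the idea of perturbing a nearly closed trajectory at an isolated point, as in the work of Kaloshin and Hunt (\cite{KH}), and the notion of a tangle from Friedman's work on random graphs (\cite{Fr}).

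In Section \ref{gap} we prove that the averaging operator on half-densities has an essential spectral gap. For volume preserving systems that are coexpanding on average, a gap of this kind was obtained by DeWitt and Dolgopyat (\cite{DD}). As in the method of Bourgain and Gamburd (\cite{BG}), we start from a nonconcentration estimate and treat one band of frequencies at a time. In place of a product theorem we use two facts: the mean of the unitary operator of $g$ over the perturbations of one size is smoothing, and this operator, suitably compressed, is close to its mean.

In Section \ref{inv} we apply the gap to the system from which the part of $g$ over a small ball has been removed. It confines absolutely continuous invariant measures to a finite dimensional family, and singular ones to sets of exponentially small volume. Neither depends on the perturbation inside the ball, and this perturbation then destroys both kinds of measures. Two analytic lemmas are given in the appendix.

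\section{Preliminaries}\label{prel}

\subsection{Words and half-densities}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$ and volume $1$. Diffeomorphisms are $C^\infty$ unless stated otherwise. A pair $(f,g)$ defines an action of the free group $\mathbb F=\langle a,b\rangle$ by $a\mapsto f$, $b\mapsto g$. An {\bf invariant measure} is a Borel probability measure preserved by this action.

An {\bf edge} is a pair $(s,y)$ with label $s\in\{a,b\}$ and origin $y\in M$; its end is $sy$. The {\bf path} of a word $w=s_\ell\cdots s_1$ from $x$ has vertices $x_m=s_m\cdots s_1x$, $0\le m\le\ell$. Its $m$-th {\bf step} runs along the edge $(s_m,x_{m-1})$ if $s_m\in\{a,b\}$, and along $(s_m^{-1},x_m)$ otherwise. Two steps are {\bf $\delta$-apart} if their edges have different labels, or have origins at distance $>\delta$.

We identify the space of real square integrable half-densities with $\cH=L^2(M)$. A diffeomorphism $h$ with Jacobian $J_h$ acts on it by the unitary operator
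$$
U_hv=J_h^{1/2}\cdot v\circ h.
$$
We have $U_{h_1h_2}=U_{h_2}U_{h_1}$ and $1_XU_h=U_h1_{hX}$, where $1_X$ is multiplication by the indicator of $X$. Let $\mu$ be the measure on $\mathbb F$ with mass $\frac12$ at the identity and $\frac18$ at each of $a^{\pm1},b^{\pm1}$, and set
$$
A=\sum_s\mu(s)U_s,\qquad \cE(v)=\|U_fv-v\|^2+\|U_gv-v\|^2=8\ip{(1-A)v}{v}.
$$

\subsection{Paths avoiding a small ball}

\begin{lemma}\label{detour}
Suppose that $(f_0,g_0)$ has no finite orbit, and let $K\ge1$. There are $\rho>0$, $\ell_0\ge 1$ and a $C^0$-neighborhood $\mathcal U$ of $(f_0,g_0)$ with the following property. For every ball $B$ of radius $\le4\rho$ there are words $w_i,w_i'$ $(1\le i\le K)$ of length $\le\ell_0$ such that for all $(f,g)\in\mathcal U$:

(i) the sets $w_iB$ are pairwise disjoint, and so are the sets $w_i'gB$;

(ii) for $x\in B$, the paths of $w_i$ from $x$ and of $w_i'$ from $gx$ use no edge $(b,y)$ with $y\in B$.
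\end{lemma}

\begin{proof}
Fix $y\in M$ and delete the edge $(b,y)$ from the graph of its orbit under $(f_0,g_0)$. Let $X$ be a component of the resulting graph. It is $f_0$-invariant, and $g_0$ maps $X\setminus\{y\}$ bijectively onto $X\setminus\{g_0y\}$. If $X$ were finite, it would contain both or neither of $y,g_0y$, and so would be a finite orbit. Thus there are paths avoiding $(b,y)$ from $y$ to $K$ distinct points, and likewise from $g_0y$. By continuity, the corresponding words satisfy (i) and (ii) for all subsets $B$ of a neighborhood of $y$ and all pairs near $(f_0,g_0)$. It remains to cover $M$ by finitely many such neighborhoods and apply the Lebesgue number lemma.
\end{proof}

In this situation we set
$$
V=\frac1K\sum_i1_BU_{w_i},\qquad V'=\frac1K\sum_i1_{gB}U_{w_i'}.
$$
By (ii), these operators do not change if $g$ is modified in a compact subset of $B$. With $\cE_B(v)=\|U_fv-v\|^2+\|1_{M\setminus B}(U_gv-v)\|^2$, we have
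\begin{equation}\label{V}
\|V\|,\ \|V'\|\le K^{-1/2},\qquad \|1_Bv-Vv\|,\ \|1_{gB}v-V'v\|\le\ell_0\,\cE_B(v)^{1/2}.
\end{equation}
Indeed, $\|Vv\|\le K^{-1}\sum_i\|1_{w_iB}v\|$, so the first bound follows from (i). The second follows from (ii) by summing the identities $1_B(U_{sw}-U_w)=U_w1_{wB}(U_s-1)$ along $w_i$. The operator $V'$ is treated in the same way.

\subsection{Random perturbations}\label{model}

Fix a pair $(f_0,g_0)$, a small $\rho>0$ and a maximal $\rho$-separated set $Y\subset M$. The balls $B(y,\rho)$, $y\in Y$, cover $M$, and no point lies in more than $N$ of the balls $B(y,4\rho)$, where $N$ depends only on $M$. We use normal coordinates on $B(y,4\rho)$.

Let $j\ge j_0$, where $j_0$ is large. A {\bf cell} of level $j$ in the chart at $y$ is a cube
$$
Q=z+2^{-j}(-2,2)^d,\qquad z\in2^{-j}\mathbb Z^d\cap B(y,2\rho).
$$
Its {\bf core} is $Q^\circ=z+2^{-j}(-1,1)^d$. The cells with given $y$, $j$ and class of $2^jz$ modulo $4\mathbb Z^d$ are disjoint, and we say that they form a {\bf layer}. Each level has $N_1=4^d|Y|$ layers.

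Fix a smooth function $\theta\ge0$ with compact support in $(-2,2)^d$ and equal to $1$ on $(-1,1)^d$. Put $\theta_Q(x)=\theta(2^j(x-z))$ and
$$
\sigma_j=j^{-j}.
$$
Let $t_Q\in\mathbb R^d$ be independent random vectors with a common smooth compactly supported density $\omega$. For a layer $\lambda$ of level $j$, let $\phi_\lambda$ be the diffeomorphism which is given by
$$
\phi_\lambda(x)=x+\sigma_j\theta_Q(x)t_Q
$$
on each cell $Q$ of $\lambda$, and is the identity elsewhere. It preserves each of these cells. List the layers $\lambda_1,\lambda_2,\dots$ in order of increasing level, and set
$$
g=g_0\circ\lim_{n\to\infty}\phi_{\lambda_n}\circ\dots\circ\phi_{\lambda_1}.
$$
Define $f$ from $f_0$ in the same way, with its own copy of the cells and its own independent variables. Since $\sum_j2^{kj}\sigma_j<\infty$ for each $k$, the compositions converge in $C^\infty$, and $(f,g)\to(f_0,g_0)$ in $C^\infty$ as $j_0\to\infty$, uniformly in the variables.

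For a cell $Q$ of $g$ in a layer $\lambda$ of level $j$, write $g=g'\circ\phi_\lambda\circ g''$, where $g''$ is the composition of the preceding layers. Put $\wQ=(g'')^{-1}Q$ and $\wQ^\circ=(g'')^{-1}Q^\circ$. For large $j_0$ the following properties hold, and likewise for $f$.

\begin{enumerate}
\item[(P1)] The maps $g',g''$ and the sets $\wQ,\wQ^\circ,g\wQ$ do not depend on the variables of $\lambda$. Outside $\wQ$, neither $g$ nor any $\phi_{\lambda_n}\circ\dots\circ\phi_{\lambda_1}$ depends on $t_Q$. On $\wQ^\circ$ we have $g(x)=g'(g''(x)+\sigma_jt_Q)$.
\item[(P2)] The maps $g,g',g''$ and their inverses are uniformly bounded in each $C^k$; let $L\ge2$ be a common Lipschitz constant. If $Q$ belongs to the chart at $y$, then $\wQ\subset B(y,3\rho)$.
\item[(P3)] For every $j\ge j_0$, the sets $\wQ^\circ$ of level $j$ from the chart at $y$ cover $B(y,\rho)$.
\end{enumerate}

To see (P3), apply all layers of level $<j$ to a given point and take a nearest lattice point $z$. The layers of level $j$ move points by only $O(\sigma_j)$, which is much less than $2^{-j}$.

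We say that a step {\bf lies in} $\wQ$ (or $\wQ^\circ$) if its edge has its origin there and carries the label of the map to which $Q$ belongs. The letter $C$ denotes various constants.

\section{Recurrence of the perturbed pair}\label{rec}

In this section the pair $(f_0,g_0)$ is arbitrary.

\subsection{Double loops}

\begin{definition}
A {\bf double loop of level $i$} consists of a point $x$ and words $u,v$ of length $\le i$ such that:

(i) $\dist(ux,x),\ \dist(vx,x)\le\sigma_i^{10}$;

(ii) the path of $u$ from $x$ has a marked step which is $2^{-i/2}$-apart from its other steps;

(iii) the path of $v$ from $x$ has a marked step which is $2^{-i/2}$-apart from all other steps of both paths.
\end{definition}

\begin{lemma}\label{double}
Almost surely there are no double loops of sufficiently large level.
\end{lemma}

\begin{proof}
Given a double loop of large level $i$, replace $x$ by a nearest point of a fixed $\sigma_i^{10}$-net. This moves the vertices by at most $L^i\sigma_i^{10}$. The sets $\wQ$ of level $i$ have diameter $O(2^{-i})$. So by (P3) there are cells $Q_1,Q_2$ of level $i$ for which the following events occur.

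$E_1$: $\dist(ux,x)\le\sigma_i^9$, the marked step of $u$ lies in $\wQ_1^\circ$, no other step of $u$ lies in $\wQ_1$, and no step of $u$ lies in $\wQ_2$.

$E_2$: $\dist(vx,x)\le\sigma_i^9$, the marked step of $v$ lies in $\wQ_2^\circ$, and no other step of $v$ lies in $\wQ_2$.

Fix the net point, the words, the marked steps and the cells. Condition on all variables except $t_{Q_2}$, and suppose that $E_2$ holds for two of its values $t,\tilde t$. By (P1), the two paths of $v$ agree before the marked step, and just after it they are at distance $\ge C^{-1}\sigma_i|t-\tilde t|$. Their remaining steps are unaffected by $t_{Q_2}$, and their last vertices are within $2\sigma_i^9$ of each other. Hence $|t-\tilde t|\le C^i\sigma_i^8$, and $E_2$ has conditional probability $\le C^i\sigma_i^{8d}$.

In the same way $\mathbb P(E_1)\le C^i\sigma_i^{8d}$. By (P1), $E_1$ does not depend on $t_{Q_2}$, so $\mathbb P(E_1\cap E_2)\le C^i\sigma_i^{16d}$. There are at most $C^i\sigma_i^{-10d}$ choices of the data, and $\sum_iC^i\sigma_i^{6d}<\infty$. Now apply the Borel--Cantelli lemma.
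\end{proof}

\subsection{Approximate stabilizers}

\begin{proposition}\label{cyclic}
Almost surely, for all large $k$ and all $x\in M$, the elements $w\in\mathbb F$ with $|w|\le k$ and $\dist(wx,x)\le\exp(-e^{k^2})$ commute with each other. So there are at most $2k+1$ of them. In particular, all stabilizers are cyclic and all orbits are infinite.
\end{proposition}

\begin{proof}
Consider a finite connected oriented graph with edges labeled by $a,b$, whose closed paths at a vertex spell a noncyclic subgroup of $\mathbb F$. We call it a {\bf tangle with error $\varepsilon$} if it is equipped with a map $p$ from its vertices to $M$ such that $\dist(s\,p(\alpha),p(\beta))\le\varepsilon$ for every edge $\alpha\to\beta$ with label $s$.

Choose a large $i_1$ such that there are no double loops of level $\ge i_1$, and put $i_{m+1}=\lceil44\,i_m\log_2i_m\rceil$. We claim that no tangle has $m$ vertices and error $\sigma_{i_m}^{11}$. Take a counterexample with the least $m$, and write $i=i_m$. If two vertices had images within $2^{-i/3}$ of each other, we could glue them and get a tangle with $m-1$ vertices and error
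$$
\sigma_i^{11}+(L+1)2^{-i/3}\le2^{-i/4}\le\sigma_{i_{m-1}}^{11}.
$$
So the images of the vertices are $2^{-i/3}$-separated. In particular, edges with the same label and origin have the same end, and we delete such repetitions.

Since the subgroup is not cyclic, there are two edges outside a spanning tree. They give closed paths $u,v$ at the root, of length $\le2m\le i$, each using its own edge once and avoiding the other one. The actual paths of $u,v$ from the image of the root follow the images of the vertices to within $L^{2m+2}\sigma_i^{11}\le\sigma_i^{10}$. So they form a double loop of level $i$. This proves the claim.

Two noncommuting elements as in the statement give a wedge of two circles, which is a tangle with at most $2k$ vertices and error $L\exp(-e^{k^2})$. Since $\log i_m=O(m\log m)$, this contradicts the claim for large $k$. Finally, pairwise commuting elements of $\mathbb F$ lie in a cyclic subgroup, which has at most $2k+1$ elements of length $\le k$.
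\end{proof}

\subsection{Return probabilities}

At distance $2^{-j/2}$, Proposition \ref{cyclic} controls words of length about $\sqrt{\log j}$. We will need longer words.

\begin{proposition}\label{return}
There is an absolute constant $c_0>0$ such that almost surely, for all large $j$ and all $x\in M$,
$$
\mu^{*n}\{w:\dist(wx,x)\le2^{-j/2}\}\le e^{-c_0n},\qquad n=\lfloor(\log j)^2\rfloor.
$$
\end{proposition}

\begin{proof}
Put $i=\lfloor\sqrt j\rfloor$, $\delta=2^{-i/2}L$ and $k=\lfloor(\log j)^{1/3}\rfloor$. Then $\log n=o(k)$, and for large $j$ we have $n\le i$ and $2^{-j/2}\le\sigma_i^{10}$. By Proposition \ref{cyclic}, for large $j$ and every $y\in M$ the set
$$
S(y)=\{h\in\mathbb F:|h|\le2k,\ \dist(hy,y)\le4L^k\delta\}
$$
has at most $4k+1$ elements.

Let $n/8\le\ell\le n$, and let $Z\subset M$ have at most $n+1$ points. Consider the path $x_0,\dots,x_\ell$ from $x$ of a uniformly random reduced word of length $\ell$. For $m\ge1$, call $x_m$ {\bf isolated} if it is at distance $>\delta$ from $Z$ and from all other vertices. Call it {\bf old} if it is within $2\delta$ of $Z$ or of an earlier vertex. We claim that
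\begin{equation}\label{iso}
\mathbb P(\text{no vertex is isolated})<3^{-\ell/40}.
\end{equation}

Suppose that no vertex is isolated. Then each vertex which is not old is within $\delta$ of a later vertex, which is old. Two such vertices cannot share this partner, since they are more than $2\delta$ apart. So at least $\ell/2$ vertices are old.

Cut the word into blocks of $k$ letters, and condition on the path up to the start $y$ of a block. Let $Z'$ consist of $Z$ and the vertices so far, so that $|Z'|\le2n+2$. We count the reduced words $w$ of a given length $m\le k$ which lead from $y$ to an old vertex. If $wy,w'y$ are both within $2\delta$ of the same point of $Z'$, then $w^{-1}w'\in S(y)$. So each point of $Z'$ accounts for at most $4k+1$ words.

The other possibility is that $w=w_2w_1$ without cancellation, $w_2\ne1$, and $\dist(wy,w_1y)\le2\delta$. Then $h=w_1^{-1}w\in S(y)$. Moreover, $w_1h^{2k}=w_2^{2k}w_1$, and the reduced form of $w_2^{2k}$ has length $\ge 2k$ and the same last letter as $w_2$. Hence $w_1$ is a suffix of the reduced form of $h^{2k}$. Thus $h$ and $|w_1|$ determine $w$, which gives at most $k(4k+1)$ words.

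Call the block {\bf bad} if its $m$-th vertex is old for some $m\ge k/10$. The conditional probability of this is at most
$$
k(4k+1)(2n+2+k)\,3^{-k/10}\le3^{-k/11}.
$$
If $\ell/2$ vertices are old, then at least $\ell/(3k)$ complete blocks are bad. This has probability at most $2^{\ell/k}3^{-\ell/33}$, which proves \eqref{iso}.

Suppose that a proportion $\ge3^{-\ell/40}$ of the reduced words of length $\ell$ move $x$ by at most $2^{-j/2}$. By \eqref{iso} with $Z=\emptyset$, one of them, $u$, has an isolated vertex. By \eqref{iso} with $Z$ the set of vertices of $u$, so does another one, $v$. The step arriving at an isolated vertex is $2^{-i/2}$-apart from the other steps of its path, and from all steps with both vertices in $Z$. Indeed, otherwise the other step would have the isolated vertex in the same role (origin or end) and the same label, so the word would not be reduced. Thus $x,u,v$ is a double loop of level $i$, contrary to Lemma \ref{double}.

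Finally, an element with law $\mu^{*n}$ is uniformly distributed given its length. The length has drift at least $\frac14$, so it is $\ge n/8$ except with exponentially small probability.
\end{proof}

\section{The essential spectral gap}\label{gap}

From now on $(f_0,g_0)$ has no finite orbit. Put
$$
\eta=1-e^{-c_0/2},\qquad\kappa=\frac{4^{-d}}{2N},\qquad K=\lceil(20/\kappa\eta)^2\rceil.
$$
Take $\rho,\ell_0,\mathcal U$ from Lemma \ref{detour}, and use this $\rho$ (decreased if necessary) in Subsection \ref{model}. Let $j_0$ be so large that always $(f,g)\in\mathcal U$. Put
$$
p_0=\frac1{2|Y|},\qquad\epsilon=\frac{\kappa p_0}{20(\ell_0+1)}.
$$
It will be important that $\epsilon$ does not depend on $j_0$.

\subsection{Delocalization of almost invariant half-densities}

For $y\in Y$ and $B=B(y,4\rho)$, let
$$
A_B=\tfrac12+\tfrac18\left(U_f+U_f^{-1}+1_{M\setminus B}U_g+U_g^{-1}1_{M\setminus B}\right).
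$$
Then $0\le A_B\le1$. Let $P_B$ be the spectral projection of $A_B$ on $[1-\eta,1]$. Like $V$ and $V'$, it does not depend on the variables of $g$ from the chart at $y$.

\begin{lemma}\label{deloc}
(i) We have $\|v-P_Bv\|\le\eta^{-1}(\cE(v)^{1/2}+\|1_Bv\|)$.

(ii) Almost surely, for all large $j$, we have $\|1_XP_B\|\le j^{-3}$ for all Borel sets $X$ of diameter $\le2^{-j/2}$.
\end{lemma}

\begin{proof}
(i) Since $1-A_B=1-A+\frac18(1_BU_g+U_g^{-1}1_B)$, we have $\|(1-A_B)v\|\le\cE(v)^{1/2}+\|1_Bv\|$. Now use the spectral theorem.

(ii) Let $u$ be supported in $X$, and let $n=\lfloor(\log j)^2\rfloor$. By Proposition \ref{return} and the symmetry of $\mu$,
$$
\ip{A_B^nu}{u}\le\ip{A^n|u|}{|u|}\le\frac12\sum_w\mu^{*n}(w)\left(\|1_{w^{-1}X}u\|^2+\|1_{wX}u\|^2\right)\le e^{-c_0n}\|u\|^2.
$$
Since $P_B\le(1-\eta)^{-n}A_B^n$, we get $\|P_B1_X\|^2\le e^{-c_0n/2}\le j^{-6}$.
\end{proof}

\subsection{Averaging over a layer}\label{bands}

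Let $\Delta\ge0$ be the Laplacian of $M$, and let $\Pi_n$ be the spectral projection of $(1+\Delta)^{1/2}$ on $[e^n,e^{n+1})$. Put $n_j=\lceil2j\log j\rceil$ and
$$
W_j=\bigoplus_{n_j\le n\le n_{j+2}}\operatorname{Im}\Pi_n.
$$
By Weyl's law, $\dim W_j\le e^{j^2}$ for large $j$. Also $\|v\|_{H^{-1}}\le\sigma_j^2\|v\|$ for $v\in W_j$.

Let $\lambda$ be a layer of $g$ of level $j$ in the chart at $y$, and let $B=B(y,4\rho)$. Denote by $G_\lambda$ the union of the sets $\wQ^\circ$ over $Q\in\lambda$, and by $\mathbb E_\lambda$ the expectation in the variables of $\lambda$ only. Set
$$
T_\lambda=1_{G_\lambda}(U_g-\mathbb E_\lambda U_g).
$$

\begin{lemma}\label{mean}
For $v\in W_j$ we have $\|1_{G_\lambda}\mathbb E_\lambda U_gv\|\le C\sigma_j\|v\|$, with $C$ independent of $j$.
\end{lemma}

\begin{proof}
We have $1_{G_\lambda}U_g=U_{g''}1_{\bigcup Q^\circ}U_{\phi_\lambda}U_{g'}$. Multiply $U_{g'}v$ by a fixed cutoff supported in $B$ and equal to $1$ on $B(y,3\rho)$, and write the result in the chart as $u(x)|dx|^{1/2}$. By (P2), $\|u\|_{H^{-1}}\le C\sigma_j^2\|v\|$. On the cores, $\mathbb E_\lambda U_{\phi_\lambda}$ sends $u$ to $\int u(x+\sigma_jt)\omega(t)\,dt$. This is a Fourier multiplier whose symbol is bounded by $C\sigma_j^{-1}(1+|\xi|)^{-1}$.
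\end{proof}

\begin{lemma}\label{conc}
Almost surely, for all large $j$, all layers $\lambda$ of $g$ of level $j$ and all $v\in W_j$,
$$
|\ip{T_\lambda V'P_Bv}{VP_Bv}|\le j^{-1}\|v\|^2.
$$
\end{lemma}

\begin{proof}
For $Q\in\lambda$ define operators $W_j\to\cH$ by
$$
\alpha_Q=1_{\wQ^\circ}VP_B,\qquad\beta_Q=1_{g\wQ}V'P_B.
$$
They do not depend on the variables of $\lambda$. Since the cells of a layer are disjoint, $\sum_Q\alpha_Q^*\alpha_Q\le1$ and $\sum_Q\beta_Q^*\beta_Q\le1$. The sets $w_i\wQ$ and $w_i'g\wQ$ have diameter $O(2^{-j})$. So by Lemma \ref{deloc}(ii), almost surely for all large $j$,
\begin{equation}\label{small}
\|\alpha_Q\|,\ \|\beta_Q\|\le j^{-3}\qquad\text{for all }Q\in\lambda.
\end{equation}

Condition on the variables outside $\lambda$, and assume \eqref{small}. The operator $X_Q=\alpha_Q^*U_g\beta_Q$ on $W_j$ now depends only on $t_Q$, so these operators are independent. The quadratic form in the statement is that of $\sum_Q(X_Q-\mathbb E_\lambda X_Q)$. We have
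$$
\|X_Q\|\le j^{-6},\qquad\sum_QX_Q^*X_Q\le j^{-6}\sum_Q\beta_Q^*\beta_Q\le j^{-6},
$$
and similarly $\sum_QX_QX_Q^*\le j^{-6}$. By Theorem \ref{bern}, for large $j$ the norm of $\sum_Q(X_Q-\mathbb E_\lambda X_Q)$ exceeds $j^{-1}$ with conditional probability at most $2e^{j^2}e^{-j^4/4}$. There are $N_1$ layers of each level, so the Borel--Cantelli lemma applies.
\end{proof}

\subsection{The gap at high frequencies}

\begin{theorem}\label{ess}
Almost surely $\cE(v)\ge\frac14\epsilon^2\|v\|^2$ on a closed subspace of $\cH$ of finite codimension.
\end{theorem}

\begin{proof}
By Lemma \ref{loc}, it suffices to show that $\cE(v)\ge\epsilon^2\|v\|^2$ on $W_j$ for all large $j$. Suppose that $v\in W_j$, $\|v\|=1$ and $\cE(v)<\epsilon^2$. We have
$$
\sum_{y\in Y}\|1_{B(y,\rho)}v\|^2\ge1\ge\sum_{y\in Y}\left(\frac{\|1_{B(y,4\rho)}v\|^2}{2N}+p_0\right).
$$
So for some $y$, with $B=B(y,4\rho)$ and $p=\|1_Bv\|^2$, we have $\|1_{B(y,\rho)}v\|^2\ge\frac p{2N}+p_0$. In particular, $p\ge p_0$. By (P3), one of the $4^d$ layers $\lambda$ of level $j$ in this chart satisfies $\|1_{G_\lambda}v\|^2\ge\kappa p$. By Lemma \ref{mean}, for large $j$,
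$$
\ip{T_\lambda v}{v}\ge\kappa p-\epsilon-C\sigma_j\ge\tfrac9{10}\kappa p.
$$

By \eqref{V} and Lemma \ref{deloc}(i), both $\|1_Bv-VP_Bv\|$ and $\|1_{gB}v-V'P_Bv\|$ are at most
$$
\zeta:=\ell_0\epsilon+K^{-1/2}\eta^{-1}(\epsilon+\sqrt p)\le\tfrac1{10}\kappa\sqrt p.
$$
Also $T_\lambda=1_BT_\lambda1_{gB}$, $\|T_\lambda\|\le2$, and $\|1_{gB}v\|=\|1_BU_gv\|\le\sqrt p+\epsilon$. Therefore
$$
|\ip{T_\lambda v}{v}-\ip{T_\lambda V'P_Bv}{VP_Bv}|\le2\zeta(2\sqrt p+\epsilon+\zeta)\le\tfrac12\kappa p.
$$
Thus $\ip{T_\lambda V'P_Bv}{VP_Bv}\ge\frac25\kappa p_0$, which contradicts Lemma \ref{conc} for large $j$.
\end{proof}

\section{Invariant measures}\label{inv}

\subsection{Removing a ball}

Apply Lemma \ref{detour} a second time, with an integer $K'\ge64/\epsilon^2$ in place of $K$, and denote the resulting data by $\rho',\ell_0',\mathcal U'$. Increase $j_0$ so that always $(f,g)\in\mathcal U'$ and all the maps $g''$ move points by less than $\rho'/2$.

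Fix $y\in M$ and write $B_m=B(y,m\rho')$. Call a cell of $g$ {\bf inner} if it is contained in $B_2$, and call its variable inner as well. The inner variables affect $g$ only in a fixed compact subset of $B_3$. We will use the following consequence of (P3) and the pigeonhole principle.

\begin{enumerate}
\item[(P4)] Among any $qN_1$ distinct points of $B_1$ there are $q$ which lie in $\wQ_1^\circ,\dots,\wQ_q^\circ$ respectively, where $Q_1,\dots,Q_q$ are distinct inner cells of one layer.
\end{enumerate}

Choose a smooth $\chi:M\to[0,1]$ with $\chi=0$ on $B_3$ and $\chi=1$ outside $B_4$. Define a self-adjoint operator $0\le A_\chi\le1$ by
$$
8\ip{(1-A_\chi)v}{v}=\cE_\chi(v):=\|U_fv-v\|^2+\int_M\chi\,|U_gv-v|^2.
$$
It does not depend on the inner variables. Explicitly,
\begin{equation}\label{kernel}
A_\chi^nv(x)=\sum_{w\in\mathbb F}\pi_n(x,w)J_w(x)^{1/2}v(wx).
\end{equation}
Here $\pi_n(x,\cdot)$ is the law after $n$ steps of the walk which, from a point $x$, applies each of $a^{\pm1}$ with probability $\frac18$, $b$ with probability $\frac18\chi(x)$, $b^{-1}$ with probability $\frac18\chi(g^{-1}x)$, and otherwise stays. This walk is symmetric: $\pi_n(x,w)=\pi_n(wx,w^{-1})$.

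\begin{lemma}\label{cut}
Almost surely $\cK=\operatorname{Ker}(1-A_\chi)$ is finite dimensional, and there is $\gamma>0$ such that $\|A_\chi v\|\le e^{-\gamma}\|v\|$ for $v\perp\cK$.
\end{lemma}

\begin{proof}
Since $\cE_{B_4}\le\cE_\chi$, inequalities \eqref{V} give
$$
\cE(v)\le\cE_\chi(v)+\left(\|1_{B_4}v\|+\|1_{gB_4}v\|\right)^2\le\left(1+8(\ell_0')^2\right)\cE_\chi(v)+\tfrac18\epsilon^2\|v\|^2.
$$
So by Theorem \ref{ess}, the number $1$ is not in the essential spectrum of $A_\chi$.
\end{proof}

In the next two subsections we fix values of all non-inner variables for which the conclusion of Lemma \ref{cut} holds. This fixes $f$, $A_\chi$, $\cK$ and $\gamma$. Constants may depend on these values.

\subsection{Absolutely continuous measures}

\begin{proposition}\label{ac}
Almost surely every absolutely continuous invariant measure vanishes on $B_1$.
\end{proposition}

\begin{proof}
Such a measure has the form $\nu=v^2\vol$ with $v\ge0$ and $U_fv=U_gv=v$. Hence $v\in\cK$. Let $q>\dim\cK$. If $\nu(B_1)>0$, we apply (P4) to points of the support of $\nu$, and find distinct inner cells $Q_1,\dots,Q_q$ of one layer $\lambda$ with $\nu(\wQ_i^\circ)>0$.

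There are countably many such collections of cells. So we may fix one of them, say of level $j$, and condition on all variables except $t_{Q_1},\dots,t_{Q_q}$. This fixes $g'$ and $g''$. For $v\in\cK$, let $\nu_1$ and $\nu_2$ be the images of $v^2\vol$ under $g''$ and $(g')^{-1}$. If $v^2\vol$ is $g$-invariant, then $\nu_2=(\phi_\lambda)_*\nu_1$. Comparing first moments in the chart, we get
$$
\sigma_j\,t_{Q_i}\int\theta_{Q_i}\,d\nu_1=\int_{Q_i}x\,d\nu_2-\int_{Q_i}x\,d\nu_1.
$$
All the integrals are fixed quadratic functions of $v$, and the one on the left is positive. So $(t_{Q_1},\dots,t_{Q_q})$ lies in the image of a fixed smooth map from an open subset of $\cK$ to $\mathbb R^{qd}$. This image has measure zero.
\end{proof}

\subsection{Singular measures}

\begin{lemma}\label{thin}
There are a constant $C_1>0$ and open sets $Z_{n,k}\subset M$ $(n,k\ge1)$, independent of the inner variables, with the following properties.

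(i) For each $k$, the $e^{-C_1n}$-neighborhood of $Z_{n,k}$ has volume $O(e^{-\gamma n})$ as $n\to\infty$.

(ii) For any values of the inner variables, any singular invariant measure $\nu$ and any $\beta>0$, there is $k$ such that $\nu(Z_{n,k})\ge1-\beta$ for all large $n$.
\end{lemma}

\begin{proof}
Choose smooth functions $\xi_i$ whose orthogonal projections $e_i$ to $\cK$ form an orthonormal basis of $\cK$, and put $Ru=\sum_i\ip{u}{e_i}\xi_i$. Then $u-Ru\perp\cK$, and $\sup|Ru|\le C_0\|u\|$ for some $C_0$. Choose a sequence of smooth functions $\varphi_k:M\to[0,1]$ such that for every compact $X$ and every open $O\supset X$, some $\varphi_k$ equals $1$ on $X$ and $0$ outside $O$. Set
$$
H_n=1+A_\chi^n1,\qquad F_{n,k}=A_\chi^n(1-R)(\varphi_kH_n),\qquad Z_{n,k}=\{|F_{n,k}|>e^{-\gamma n/2}\}.
$$
Note that $H_n\ge1$, and that $H_n$ converges in $\cH$ to some $H_\infty$.

(i) By Lemma \ref{cut}, $\|F_{n,k}\|=O(e^{-\gamma n})$. Since $A_\chi$ is bounded on $C^1(M)$, the Lipschitz constant of $F_{n,k}$ is $O(C^n)$, where $C$ does not depend on $k$. So for a suitable $C_1$ and all large $n$, we have $|F_{n,k}|\ge\frac12e^{-\gamma n/2}$ on the neighborhood in question. Now apply Chebyshev's inequality.

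(ii) Choose a compact set $X$ of volume zero with $\nu(X)\ge1-\beta/2$. Then choose $k$ such that $\varphi_k=1$ on $X$ and $C_0\|\varphi_kH_\infty\|<\beta^2/4$. Let $n$ be large, and put $D=X\setminus Z_{n,k}$. Since $A_\chi$ preserves positivity, on $D$ we have
$$
A_\chi^n(\varphi_kH_n)\le C_0\|\varphi_kH_n\|\,A_\chi^n1+e^{-\gamma n/2}\le\tfrac14\beta^2H_n.
$$
By \eqref{kernel}, this gives
$$
\int\sum_w\pi_n(x,w)\,1_D(x)1_D(wx)\,\frac{J_w(x)^{1/2}H_n(wx)}{H_n(x)}\,d\nu(x)\le\frac{\beta^2}4.
$$
Since $\nu$ is invariant, the involution $(x,w)\mapsto(wx,w^{-1})$ preserves the measure $\pi_n(x,w)\,d\nu(x)$. It also inverts the fraction. As $s+s^{-1}\ge2$ for $s>0$, the inequality remains true when the fraction is replaced by $1$.

The left side then becomes $\ip{\mathsf P^n1_D}{1_D}_{L^2(\nu)}$, where $\mathsf P$ is the Markov operator of the walk. This operator is self-adjoint, fixes the constants, and is nonnegative because the walk stays with probability $\ge\frac12$. So the left side is at least $\nu(D)^2$. Thus $\nu(D)\le\beta/2$, which proves (ii).
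\end{proof}

\begin{proposition}\label{sing}
Almost surely every singular invariant measure vanishes on $B_1$.
\end{proposition}

\begin{proof}
Fix an integer $q>(C_1+1)d/\gamma$. Take $k\ge1$, integers $m_1,\dots,m_q$, and distinct inner cells $Q_1,\dots,Q_q$ of one layer. Put $X=\bigcap_if^{-m_i}\wQ_i^\circ$. We claim that almost surely, for all large $n$,
\begin{equation}\label{empty}
X\cap\bigcap_{i=1}^q(gf^{m_i})^{-1}Z_{n,k}=\emptyset.
\end{equation}

Condition on all variables except $t_{Q_1},\dots,t_{Q_q}$. This fixes $X$. Choose in $X$ an $e^{-(C_1+1)n}$-net with $O(e^{(C_1+1)dn})$ points. If \eqref{empty} fails and $n$ is large, then for some point $x$ of the net, all the points $gf^{m_i}x$ are within $e^{-C_1n}$ of $Z_{n,k}$. By (P1), these $q$ points are independent, and have densities bounded uniformly in $x$ and $n$. So by Lemma \ref{thin}(i), the probability of failure is $O(e^{(C_1+1)dn-q\gamma n})$. This is summable, which proves the claim. Since there are countably many choices of the data, almost surely the claim holds for all of them.

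Now let $\nu$ be a singular invariant measure with $\nu(B_1)>0$. For $m\ge1$ the sets $g^i\operatorname{Fix}(f^m)$, $i\in\mathbb Z$, are disjoint, since stabilizers are cyclic by Proposition \ref{cyclic}. So the periodic points of $f$ form a $\nu$-null set. By the Poincar\'e recurrence theorem, the $f$-orbit of $\nu$-almost every point of $B_1$ contains infinitely many distinct points of $B_1$. By (P4), one of the countably many sets $X$ above has $\nu(X)>0$.

Choose $k$ by Lemma \ref{thin}(ii) with $\beta=\nu(X)/(2q)$. Since $\nu$ is invariant, the left side of \eqref{empty} has measure $\ge\nu(X)/2$ for all large $n$. This is a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $M$ be a closed connected manifold of positive dimension, and let $1\le r\le\infty$. The set of pairs $(f,g)\in\Diff^r(M)^2$ with no common invariant probability measure is $C^0$-open and $C^r$-dense.
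\end{theorem}

\begin{proof}
If pairs $(f_n,g_n)$ converge uniformly to $(f,g)$ and have invariant measures $\nu_n$, then any weak limit point of $\nu_n$ is invariant under $(f,g)$. This gives openness.

For density we may take $r=\infty$. By Proposition \ref{cyclic}, the pairs with no finite orbit are dense. Let $(f_0,g_0)$ be such a pair, and let $(f,g)$ be its random perturbation, with $j_0$ as large as we wish. Cover $M$ by finitely many balls of radius $\rho'$, and apply Propositions \ref{ac} and \ref{sing} to each of them. We find that almost surely $(f,g)$ has neither an absolutely continuous nor a singular invariant measure. But both parts of the Lebesgue decomposition of an invariant measure are preserved by $f$ and $g$. So $(f,g)$ has no invariant measure at all.
\end{proof}

Of course, the same statement follows for $m$-tuples with any $m\ge2$.

\begin{corollary}\label{cor}
For an open dense set of pairs $(f,g)\in\Diff^r(M)^2$ the following statements hold.

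(i) Let $\nu$ be a stationary measure for a finitely supported probability measure whose support generates the group $\langle f,g\rangle$. Then there are $C,\alpha>0$ such that $\nu(B(x,\delta))\le C\delta^\alpha$ for all $x\in M$ and $\delta>0$.

(ii) We have $\|A\|<1$. If $w_n$ is the random walk on $\mathbb F$ with step distribution $\mu$, then for almost every $x$ with respect to volume, $J_{w_n}(x)$ almost surely tends to zero exponentially fast.
\end{corollary}

\begin{proof}
Take the set of Theorem \ref{main}.

(i) By \cite{GKM}, Theorem 1.1, every stationary measure satisfies such a bound, provided that the Lipschitz constants of the random diffeomorphism and its inverse have a finite positive moment and there is no common invariant measure.

(ii) If $\|A\|=1$, there are unit vectors $v_n$ with $\cE(v_n)\to0$. Then any weak limit point of $v_n^2\vol$ is an invariant measure. So $\|A\|<1$. Since $\mathbb E\int_MJ_{w_n}^{1/2}=\ip{A^n1}{1}\le\|A\|^n$, the last statement follows from the Borel--Cantelli lemma.
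\end{proof}

\section{Appendix: two analytic lemmas}

\subsection{The matrix Bernstein inequality}

\begin{theorem}[\cite{Tr}, Theorem 1.6]\label{bern}
Let $S_i$ be finitely many independent random $D\times D$ matrices with $\mathbb ES_i=0$ and $\|S_i\|\le R$. Suppose that $\sum_i\mathbb ES_iS_i^*$ and $\sum_i\mathbb ES_i^*S_i$ have norms $\le s^2$. Then for all $t\ge0$,
$$
\mathbb P\Big(\Big\|\sum_iS_i\Big\|\ge t\Big)\le2D\exp\Big(-\frac{t^2/2}{s^2+Rt/3}\Big).
$$
\end{theorem}

\subsection{Localization in frequency}

The next lemma is a version of the IMS localization formula. We use the notation of Subsection \ref{bands}.

\begin{lemma}\label{loc}
Suppose that $\cE(v)\ge\epsilon^2\|v\|^2$ on $W_j$ for all large $j$. Then for large $J$ we have $\cE(v)\ge\frac14\epsilon^2\|v\|^2$ on $\bigoplus_{n\ge n_{J+1}}\operatorname{Im}\Pi_n$.
\end{lemma}

\begin{proof}
Let $U$ be $U_f$ or $U_g$. It is bounded on $H^1$ and $H^{-1}$, so $\|\Pi_nU\Pi_m\|\le Ce^{-|n-m|}$.

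Let $\mathbf e_j$, $j\ge J$, be an orthonormal basis of $\ell^2$. Define unit vectors $\psi(n)\in\ell^2$ as follows. For $n\le n_{J+1}$ put $\psi(n)=\mathbf e_J$. As $n$ goes from $n_{j+1}$ to $n_{j+2}$, let $\psi(n)$ rotate at constant speed from $\mathbf e_j$ to $\mathbf e_{j+1}$. Since $n_{j+1}-n_j\to\infty$, we have $\|\psi(n)-\psi(m)\|\le\tau|n-m|$, where $\tau\to0$ as $J\to\infty$.

The map $\Psi v=\sum_n\psi(n)\otimes\Pi_nv$ is an isometry $\cH\to\ell^2\otimes\cH$, and
$$
\Psi U-(1\otimes U)\Psi=\sum_{n,m}(\psi(n)-\psi(m))\otimes\Pi_nU\Pi_m.
$$
Grouping the terms by the value of $n-m$, we see that this operator has norm $\le C\tau$. If $v$ lies in the subspace in the statement, then $\Psi v=\sum_j\mathbf e_j\otimes v_j$ with $v_j\in W_j$. Hence
$$
\epsilon\|v\|\le\Big(\sum_j\cE(v_j)\Big)^{1/2}\le\cE(v)^{1/2}+2C\tau\|v\|,
$$
and it remains to choose $J$ with $2C\tau\le\epsilon/2$.
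\end{proof}

\end{document}
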